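\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\A}{\mathfrak{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ran}{\mathrm{Ran}\,}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{The Logarithmic Entanglement Bound for Gapless Spin Chains with Linear Dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a pure translation invariant ground state of a quantum spin chain
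with short range interactions which is gapless, but not at every momentum.
We show that the entanglement entropy of an interval grows at least
logarithmically with its length. No further symmetry, integrability or scaling
limit is assumed.
\end{abstract}

\section{Notations}

Let $\A$ be the quasi-local $C^*$-algebra of a spin chain over $\ZZ$, with the
same full matrix algebra at each site. For an interval $I\subset\RR$, bounded or
not, we write\\[1ex]
$\A(I)\quad\ldots$ $C^*$-subalgebra generated by the sites in $I$,\\
$\EE_I\quad\ldots$ trace preserving conditional expectation onto $\A(I)$,\\
$I^s\quad\ldots$ set of points at distance at most $s$ from $I$.\\[1ex]
For a state $\varphi$ of a finite system with disjoint parts $\sA,\sB,\sC$ we
write\\[1ex]
$S_\varphi(\sB)\quad\ldots$ von Neumann entropy of the restriction
$\varphi_\sB$, with natural logarithm,\\
$S_\varphi(\sC|\sB)=S_\varphi(\sB\sC)-S_\varphi(\sB)$,\\
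$I_\varphi(\sA:\sC|\sB)=S_\varphi(\sC|\sB)-S_\varphi(\sC|\sA\sB)$.\\[1ex]
Further notations are\\[1ex]
$\one(X\le\theta)\quad\ldots$ spectral projection of a self-adjoint operator $X$,\\
$\hat g(\nu)=\int g(t)e^{i\nu t}dt\quad\ldots$ Fourier transform,\\
$|z|=|t|+|x|$ for a space-time translation $z=(t,x)\in\RR\times\ZZ$.

\section{Introduction}

Let $S(L)$ be the entropy of $L$ consecutive spins in the ground state of a
chain. By the theorem of Hastings, $S$ is bounded if there is a spectral gap
(\cite{Hastings,Matsui}). For a gapless chain whose excitations have linear
dispersion, conformal field theory predicts that $S(L)$ diverges like $\log L$
(\cite{HLW,VLRK,CC}). Logarithmic growth has been proved for quasifree chains
(see e.g.\ \cite{FHM,JK,FZ}). For interacting chains there are upper bounds
from thermodynamics (\cite{BC,GA}), and an anomalous symmetry is known to force
$S$ to be unbounded (\cite{Matsui,LYZZ}). We know of no result which derives a
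divergence of $S$, at any rate, from the excitation spectrum alone.

Gaplessness by itself is not sufficient, since the Heisenberg ferromagnet has a
product ground state. Liu and Yi conjectured that the unique ground state of a
short range chain either obeys an area law or has at least logarithmic
entropy, with half-chain algebras of type I and III$_1$ respectively
(\cite[Conjecture 1.5]{LY}). They proved this for gauge invariant free fermions
without a flat band at the Fermi energy. They also showed that arbitrarily slow
divergence can occur if the interaction decays only faster than all powers.

We show that for every pure translation invariant ground state of a short range
interaction at least one of the following holds.
\begin{enumerate}
\item There is a spectral gap.
\item The energy-momentum spectrum reaches zero energy at every momentum.
\item $\liminf_{L\to\infty}S(L)/\log L>0$.
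\end{enumerate}
The second alternative fails precisely when, after enlarging the unit cell,
energy and momentum satisfy $H\ge c|P|$ with a velocity $c>0$. This inequality
is all that we mean by linear dispersion. For finite range chains with this
property we obtain the converse of Hastings' theorem and the entropy dichotomy
conjectured in \cite{LY}. The result follows from a criterion at a single length
scale: if $S(2a)-S(a)$ lies below a fixed threshold for one large $a$, then the
gap is at least $1/(2a)$.

The proof has two parts. A small entropy increment gives a local projection
which nearly annihilates the ground state, and on whose kernel all states are
approximate Markov chains. A quantitative Reeh-Schlieder argument spreads this
property over a larger region. We then show that at low energies the region can
be doubled again and again, with improving accuracy and a summable loss of
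energy. In the limit local observables do not evolve at low energies, which
means that there is a gap.

\section{Spin chains with short range interactions}

We fix a translation invariant interaction $(H_\Lambda)$, indexed by the finite
sets $\Lambda\subset\ZZ$. We assume that it has short range, i.e.\
$\sum_{\Lambda\ni0}\|H_\Lambda\|e^{\mu\,\mathrm{diam}\,\Lambda}<\infty$ for some
$\mu>0$. It generates a strongly continuous group $\tau_t$ of automorphisms of
$\A$ which commutes with the shift. We use the Lieb-Robinson bound in the
following form (\cite{LR,NSY}). The prefactor does not depend on the length of
$I$, because an interval has at most two end points.

\begin{pro}\label{lr}
There is $v\ge1$ such that for all intervals $I$, $A\in\A(I)$, $t\in\RR$ and
$s\ge0$
$$\|\tau_t(A)-\EE_{I^s}\tau_t(A)\|\le v\,\|A\|\,e^{v|t|-s/v}\;.$$
\end{pro}

Let $\omega$ be a pure translation invariant ground state. We identify $\A$ with
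its irreducible image in the GNS representation, with cyclic vector $\Omega$.
Time evolution and shift are implemented by
$$V(z)=e^{itH-ixP},\qquad A(z):=V(z)AV(z)^*,\qquad z=(t,x),$$
where $H\ge0$ and $P$ commute, $\|P\|\le\pi$ and $H\Omega=P\Omega=0$. We put
$\Pi_e=\one(H\le e)$. The gap $\gamma$ is the infimum of the spectrum of $H$ on
$\Omega^\perp$.

By irreducibility, a bounded sequence which commutes asymptotically with every
element of $\A$ has only scalars as weak limit points. In particular
$A(0,x)\to\omega(A)$ weakly as $x\to\infty$, and $\ker P=\mathbb{C}\Omega$.

Next we collect the facts about entropy that will be needed. Part (i) is from
\cite{LiebRuskai}, part (ii) is the theorem of Fawzi and Renner (\cite{FR}), and
part (iii) is the area law in infinite volume (\cite{Hastings,Matsui,LYZZ}).

\begin{pro}\label{ent}
Let $\varphi$ be a state of a finite system with disjoint parts
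$\sA,\sB,\sC,\sD$.
\begin{enumerate}
\item[(i)] $I_\varphi(\sA:\sC|\sB)\ge0$ and
$S_\varphi(\sC|\sB)+S_\varphi(\sC|\sD)\ge0$. The relative entropy
$S(\cdot\|\cdot)$ does not increase under restriction.
\item[(ii)] There is a channel $\mathcal{R}$ from $\sB$ to $\sB\sC$ with
$$\|\varphi_{\sA\sB\sC}-(\mathrm{id}\otimes\mathcal{R})\varphi_{\sA\sB}\|_1
\le2\,I_\varphi(\sA:\sC|\sB)^{1/2}\;.$$
\item[(iii)] If the interaction has finite range and $\gamma>0$, then
$S(L):=S_\omega(\{1,\dots,L\})$ is bounded.
\end{enumerate}
\end{pro}

The second inequality in (i), with $\sC$ a single site, shows that $S(L)$ is
nondecreasing.

We shall often smear in time, as is customary in connection with
Proposition \ref{lr} (see e.g.\ \cite{HK}). For a Schwartz function $g$ put
$A_g=\int g(t)\tau_t(A)dt$. Then
\begin{gather}\label{transfer}
\mathrm{supp}\,\hat g\subset(-\infty,\nu]\quad\Longrightarrow\quad
A_g\Pi_e=\Pi_{e+\nu}A_g\Pi_e\quad\forall e\in\RR,
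\end{gather}
and $\Pi_eA_g\Pi_e=\Pi_eA\Pi_e$ if $\hat g=1$ on $[-e,e]$. We fix a Schwartz
function $g_0\ge0$ with $\int g_0=1$ and
$\mathrm{supp}\,\hat g_0\subset[-1,1]$, and define
$$M_\kappa(A)=\int\kappa\,g_0(\kappa t)\,\tau_t(A)\,dt\;.$$

\section{The spectrum condition}

Let $\Sp\subset[0,\infty)\times\RR/2\pi\ZZ$ be the spectrum of the
representation $V$.

\begin{definition}
The state $\omega$ is called totally gapless if $(0,k)\in\Sp$ for all $k$. It
satisfies the spectrum condition with velocity $c\in(0,1]$ if $H\ge c|P|$.
\end{definition}

\begin{pro}\label{cone}
The state $\omega$ is not totally gapless if and only if there is an integer
$p\ge1$ such that, after grouping $p$ consecutive sites into one, it satisfies
the spectrum condition with some velocity.
\end{pro}
\begin{proof}
The grouped chain has the spectrum $\{(e,pk);\,(e,k)\in\Sp\}$, so the condition
is sufficient.

For the converse we recall why $\Sp$ is closed under addition (cf.\
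\cite{BDN}). Given two points of $\Sp$, smearing in space and time gives
$A_1,A_2\in\A$ with $A_i\Omega\ne0$ whose energy-momentum transfers lie in
arbitrarily small neighbourhoods of these points. The vector $A_1(0,x)A_2\Omega$
has spectral support near the sum of the points, and its norm tends to
$\|A_1\Omega\|\|A_2\Omega\|\ne0$ as $x\to\infty$.

Thus $\{k;\,(0,k)\in\Sp\}$ is a closed subsemigroup of the circle, hence a closed
subgroup. If it is proper, it has a finite order $p$. After grouping $p$ sites,
$(0,0)$ is the only point of the spectrum with zero energy. So there is $m>0$
such that $e\ge m$ at all points $(e,k)$ of the spectrum with
$\pi/2\le|k|\le\pi$. For a point with $0<|k|\le\pi$ take
$j=\lfloor\pi/|k|\rfloor$. Then $\pi/2\le j|k|\le\pi$, and additivity gives
$e\ge m/j\ge m|k|/\pi$.
\end{proof}

The condition holds for gapped chains and, by the exact solution, for the
critical Ising chain. It is expected for every chain with a conformal low energy
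limit and finitely many soft momenta. The ferromagnet is totally gapless,
because $j$ magnons of momentum $k/j$ have total energy $O(1/j)$.

\section{The logarithmic lower bound}

Our main result is the following criterion.

\begin{theorem}\label{main}
For all $v\ge1$ and $c\in(0,1]$ there are $\eta>0$ and $a_0\in\mathbb{N}$ with
the following property. Let $\omega$ be a pure translation invariant ground
state of a short range interaction. Suppose that Proposition \ref{lr} holds with
the constant $v$ and that $H\ge c|P|$. If
\begin{gather}\label{plateau}
S(2a)-S(a)\le\eta
\end{gather}
for one integer $a\ge a_0$, then $\gamma\ge1/(2a)$.
\end{theorem}

The constants do not depend on the dimension of the spins.

\begin{cor}\label{log}
Let $\omega$ be a pure translation invariant ground state of a short range
interaction.
\begin{enumerate}
\item[(i)] If $H\ge c|P|$ and $\gamma<\infty$, then for all $L$, with
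$1/0=\infty$,
$$S(L)\ge\eta\,\log_2\frac{\min(L,1/\gamma)}{2a_0}\;.$$
\item[(ii)] If $\gamma=0$ and $\omega$ is not totally gapless, then
$\liminf S(L)/\log L>0$.
\item[(iii)] If the interaction has finite range and $\omega$ is not totally
gapless, then $S$ is bounded if and only if $\gamma>0$.
\end{enumerate}
\end{cor}
\begin{proof}
Theorem \ref{main} gives $S(2^ja_0)-S(2^{j-1}a_0)>\eta$ for all $j\ge1$ with
$2^ja_0<\min(L,1/\gamma)$. Summing over $j$ and using the monotonicity of $S$ we
get (i). Part (ii) follows by applying (i) to the grouped chain of
Proposition \ref{cone}, and (iii) follows from (ii) and
Proposition \ref{ent}(iii).
\end{proof}

From now on we assume $H\ge c|P|$. The proof of the theorem is an induction on
the length scale, and the next definition describes the object which is carried
from one scale to the next. We fix a smooth function $h:[0,1]\to[0,1]$ with
$h=0$ on $[0,1/2]$ and $h(1)=1$.

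\begin{definition}
Let $r\in\mathbb{N}$, $0<E\le c/4$ and $R=Er$. A marker for $(E,r)$ is an
operator $Z=M_{ER^{-3/4}}(Z^\flat)$, where $Z^\flat\in\A([-r,r])$ and
$0\le Z^\flat\le1$, with the following properties.
\begin{enumerate}
\item[(M1)] $\|(Z(z)-Z)\Pi_E\|\le R^{-5}$ for $|z|\le r$.
\item[(M2)] For each self-adjoint $A\in\A((-\infty,0])$ there is a self-adjoint
$Y\in\A((-\infty,-r])$ with $\|Y\|\le R\|A\|$ and
$$\|\Pi_EZ(A-Y)Z\Pi_E\|\le R^{-5}\|A\|\;.$$
\end{enumerate}
The number $\omega(h(Z))$ is called the weight of $Z$.
\end{definition}

A marker thus selects a nearly translation invariant family of low energy
states, on which an observable of a half-chain can be replaced by an observable
of a shorter half-chain. We cannot simply take $Z=1$, since (\ref{plateau})
contains information about the ground state only.

In the rest of this section we construct a marker from (\ref{plateau}). The
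positivity of the operator $K$ in the next proof is the operator form of weak
monotonicity due to Lin, Kim and Hsieh (\cite{LKH}). The control of a Markov
property by a local combination of entropies is taken from the entanglement
bootstrap (\cite{SKK}).

\begin{lem}\label{proj}
Suppose that (\ref{plateau}) holds for some $a$ and $\eta>0$. Then there is a
projection $G\in\A((-2a,a])$ with $\omega(G)\le3\eta^{1/2}$ and the following
property. For each self-adjoint $A\in\A((-\infty,0])$ there is a self-adjoint
$Y\in\A((-\infty,-a])$ with $\|Y\|\le\|A\|$ and
$$\|(1-G)(A-Y)(1-G)\|\le3\eta^{1/4}\|A\|\;.$$
\end{lem}
\begin{proof}
Let $\sB=(-2a,-a]$, $\sC=(-a,0]$ and $\sD=(0,a]$. Let $\rho$ be the density
matrix of $\omega$ on $\sB\sC\sD$, made invertible by a small admixture of the
tracial state, and put
$$K=\log\rho_\sB-\log\rho_{\sB\sC}+\log\rho_\sD-\log\rho_{\sC\sD}\;.$$
As the admixture tends to zero, $\omega(K)$ tends to $2(S(2a)-S(a))$. We may
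therefore assume $\omega(K)\le3\eta$.

Let $\varphi$ be any state on $\sA\sB\sC\sD$, where $\sA$ is a further finite
system. We have
$$\varphi(\log\rho_\sB-\log\rho_{\sB\sC})=S_\varphi(\sC|\sB)
+S(\varphi_{\sB\sC}\|\rho_{\sB\sC})-S(\varphi_\sB\|\rho_\sB),$$
and likewise with $\sD$ in place of $\sB$. Proposition \ref{ent}(i) gives
\begin{gather}\label{K}
\varphi(K)\ge S_\varphi(\sC|\sB)+S_\varphi(\sC|\sD)\ge I_\varphi(\sA:\sC|\sB)\ge0\;.
\end{gather}
Hence $K\ge0$, and $G=1-\one(K\le\eta^{1/2})$ satisfies
$\omega(G)\le3\eta^{1/2}$.

By approximation it suffices to prove the last assertion, with $2$ in place of
$3$, when $\|A\|=1$ and $A$ is supported in $\Lambda\sB\sC$ for a finite set
$\Lambda$ to the left of $\sB$. Let $\xi$ be a Hermitian matrix on
$\Lambda\sB\sC\sD$ with $\xi=(1-G)\xi(1-G)$ and $\|\xi\|_1=1$, and let $\xi_\pm$
be its positive and negative parts. Adjoin a qubit to $\Lambda$ to form $\sA$,
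and consider the state
$$\varphi=|0\rangle\langle0|\otimes\xi_++|1\rangle\langle1|\otimes\xi_-\;.$$
It is supported in $\ker G$, so $I_\varphi(\sA:\sC|\sB)\le\eta^{1/2}$ by
(\ref{K}). With the channel of Proposition \ref{ent}(ii) put
$Y=(\mathrm{id}\otimes\mathcal{R}^*)(A)$. This is a self-adjoint contraction on
$\Lambda\sB$, and
$$\mathrm{Tr}\,\xi(A-Y)=\varphi(\sigma_z\otimes(A-Y))\le2\eta^{1/4}\;.$$
The left side is affine in $\xi$ and in $Y$. By the minimax theorem there is one
self-adjoint contraction $Y$ for which the bound holds for all such $\xi$.
\end{proof}

Given a projection $G\in\A((-2a,a])$ we define
\begin{gather}\label{X}
\bar G=\frac1{a^2}\sum_{x=0}^{a-1}\int_0^aG(t,x)\,dt,\qquad
X=\EE_{[-(2v^2+2)a,\,(2v^2+2)a]}\,\bar G\;.
\end{gather}
Then $0\le X\le1$, and $\|X-\bar G\|\le ve^{-va}$ by Proposition \ref{lr}.

The next lemma is a quantitative version of the argument of Reeh and Schlieder
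(\cite{RS}). As in the treatment of static spacetimes in \cite{Strohmaier}, we
first pass to complex times and then use unique continuation in space.

\begin{lem}\label{rs}
For $\epsilon,\beta,\ell>0$ there are $\theta\in(0,1]$ and $a_1$, depending only
on these numbers and on $v,c$, such that for all $a\ge a_1$ and all projections
$G\in\A((-2a,a])$
$$\|G(z)\,e^{-\beta aH}\,\one(X\le\theta)\|\le\epsilon\qquad\forall\,|z|\le\ell a\;.$$
\end{lem}
\begin{proof}
Suppose not. Then there are chains, numbers $a\to\infty$, projections $G$,
points $|z|\le\ell a$ and unit vectors $\Psi,\chi$, all depending on an index
$n$, such that $\langle\Psi,\bar G\Psi\rangle\to0$ and
$|\langle\chi,GV(z)^*e^{-\beta aH}\Psi\rangle|>\epsilon$. Put
$$F_n(\zeta,y)=\langle\chi,G\,e^{-ia\zeta H+iayP}\Psi\rangle\;.$$
By the spectrum condition $F_n$ is holomorphic and bounded by $1$ in the tube
$\mathrm{Im}\,\zeta<-|\mathrm{Im}\,y|/c$. After passing to a subsequence it
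converges there locally uniformly to a function $F$. We have $|F_n|>\epsilon$ at
the points $(t/a-i\beta,x/a)$, where $z=(t,x)$. These points stay in a compact
subset of the tube, so $F\ne0$.

For real $y$ the function $F_n(\cdot,y)$ is continuous on the closed lower half
plane. Fix $\zeta$ with $\mathrm{Im}\,\zeta<0$, and let $m\in(0,1]$ be the
minimum on $[0,1]$ of the Poisson kernel at $\zeta$. Since $\log|F_n|$ is
subharmonic and nonpositive, Jensen's inequality gives
$$|F_n(\zeta,y)|\le\Big(\int_0^1|F_n(s,y)|^2ds\Big)^{m/2}.$$
Averaging over $y=x/a$ and using concavity we get
$$\frac1a\sum_{x=0}^{a-1}|F_n(\zeta,x/a)|\le\langle\Psi,\bar G\Psi\rangle^{m/2}\to0\;.$$
Thus $F(\zeta,\cdot)$ vanishes on $[0,1]$, and hence identically. As $\zeta$ was
arbitrary, $F=0$, which is a contradiction.
\end{proof}

\begin{pro}\label{start}
For each integer $R\ge2v^2+2$ there are $\eta>0$ and $a_0$, depending only on
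$v,c,R$, such that (\ref{plateau}) with $a\ge a_0$ implies the existence of a
marker for $(E,r)=(1/a,Ra)$ of weight at least $1/2$.
\end{pro}
\begin{proof}
Let $G$ be as in Lemma \ref{proj} and $X$ as in (\ref{X}). Put $N=32R^6$,
$\epsilon=1/N$ and $\kappa=ER^{-3/4}$. Choose $\ell\ge R+2$, independent of $a$,
such that the integral of $\kappa g_0(\kappa t)$ over $|t|>(\ell-R)a$ is at most
$\epsilon$. Starting from $\theta_0=1$, Lemma \ref{rs} gives successively
$\theta_1,\dots,\theta_N\in(0,1]$, depending only on $v,c,R$, such that for large
$a$ the projections $Q_j=\one(X\le\theta_j)$ satisfy
\begin{gather}\label{Q}
\|G(z)e^{-\epsilon aH}Q_{j+1}\|\le\epsilon\,\theta_j^{1/2},\qquad
|z|\le\ell a,\quad0\le j<N\;.
\end{gather}
We define $Z^\flat=\epsilon\sum_{j=1}^NQ_j\in\A([-r,r])$ and
$Z=M_\kappa(Z^\flat)$. For large $a$ we have $E\le c/4$. By (\ref{transfer}),
$Z$ and its translates map $\Ran\Pi_E$ into $\Ran\Pi_{2E}$.

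To prove (M1) let $|z|\le r$. From $1-Q_j\le X/\theta_j$ and (\ref{Q}) we get,
for large $a$,
$$\|(1-Q_j(z))e^{-\epsilon aH}Q_{j+1}\|^2\le\epsilon^2+ve^{-va}/\theta_j\le4\epsilon^2\;.$$
Let $\Gamma$ be the column operator with entries $Q_{j+1}e^{-\epsilon aH/2}$ and
$(1-Q_j(z))e^{-\epsilon aH/2}$. The diagonal entries of $\Gamma\Gamma^*$ have
norm at most $1$ and the other two at most $2\epsilon$, so
$\|\Gamma\|^2\le1+2\epsilon$. For a unit vector $\Phi\in\Ran\Pi_{2E}$ we have
$\|e^{-\epsilon aH/2}\Phi-\Phi\|\le\epsilon$, and therefore
$$\langle\Phi,Q_{j+1}\Phi\rangle\le\langle\Phi,Q_j(z)\Phi\rangle+6\epsilon\;.$$
Averaging over $j$ gives $\langle\Phi,(Z^\flat-Z^\flat(z))\Phi\rangle\le7\epsilon$.
The same bound for $-z$ and $V(z)^*\Phi$ gives the opposite sign. Thus
$\|\Pi_{2E}(Z^\flat(z)-Z^\flat)\Pi_{2E}\|\le7\epsilon\le R^{-5}$, and (M1)
follows by smearing.

To prove (M2) let $|x|\le r$. By (\ref{Q}) and the choice of $\ell$ we have
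$\|G(0,x)e^{-\epsilon aH}Z\|\le2\epsilon$. Since
$\|(1-e^{-\epsilon aH})\Pi_{2E}\|\le2\epsilon$, it follows that
$\|G(0,x)Z\Pi_E\|\le4\epsilon$. Let $Y_0=A$ have norm $1$. The translates of
Lemma \ref{proj} by $0,-a,\dots,-(R-1)a$ give self-adjoint contractions
$Y_i\in\A((-\infty,-ia])$, $i\le R$, with
$$\|\Pi_EZ(Y_i-Y_{i+1})Z\Pi_E\|\le3\eta^{1/4}+16\epsilon\;.$$
This is at most $R^{-6}$ for small $\eta$, and we take $Y=Y_R$.

Finally
$$\omega(1-h(Z))\le\|h'\|_\infty\,\omega(1-Z^\flat)
\le\|h'\|_\infty\frac{3\eta^{1/2}+ve^{-va}}{\min_j\theta_j},$$
which is at most $1/2$ for small $\eta$ and large $a$.
\end{proof}

\section{Doubling the length scale}

The induction step reads as follows.

\begin{pro}\label{step}
There is $R_*$, depending only on $v$ and $c$, with the following property. If
$Z$ is a marker for $(E,r)$ and $R=Er\ge R_*$, then there is a marker $Z'$ for
$(E(1-R^{-1/4}),2r)$ with $\omega(h(Z'))\ge\omega(h(Z))-1/R$.
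\end{pro}

We consider an arbitrary sequence of markers $Z_n$ for $(E_n,r_n)$ with
$R_n\to\infty$. The chain may depend on $n$, but $v$ and $c$ are fixed. It
suffices to prove the conclusion for all large $n$. All objects below are
sequences, the index $n$ is suppressed, and finitely many values of $n$ may be
ignored. Note that $r\ge R$. We put
$$\Delta=ER^{-1/4},\qquad\delta=ER^{-1/2}\;.$$

All sequences of vectors and bounded operators are assumed to have norm
$O(R^q)$ for some $q$. We call a sequence bounded if its norm is $O(1)$, and
negligible if its norm is $O(R^{-q})$ for all $q$. The sign $\approx$ means
equality up to a negligible sequence. An estimate which holds for every sequence
of values of a parameter holds uniformly in this parameter, as one sees by
choosing a nearly worst value for each $n$. We use this whenever we sum or
integrate estimates.

We call $A$ \emph{local} if it is $\approx$ to an element of
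$\A([-\ell r,\ell r])$ for some constant $\ell$, and \emph{half-local} if the
same is true with $\A((-\infty,\ell r])$. Both kinds of sequences form
$*$-algebras. By Proposition \ref{lr} they are preserved by translations
$z=O(r)$. They are also preserved by smearing with a function whose modulus is
$\kappa|g(\kappa t)|$, where $g$ is a fixed Schwartz function and
$\kappa r\ge R^{1/5}$. More precisely, if $s$ and $\kappa s$ exceed a positive
power of $R$, then such a smearing enlarges the support by at most $s$, up to a
negligible error. To see this, split the integral at $|t|=s/(2v^2)$.

If $W$ is bounded, self-adjoint and local, then so is $f(W)$ for a fixed smooth
real $f$, and $e^{isW}$ is local for $|s|\le R$. The support does not grow under
these operations. In particular $Z$ and $f(Z)$ are $\approx$ to elements of
$\A([-2r,2r])$. For a half-local $A$ we can therefore choose $z=O(r)$ such that
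$Z(z)$ is supported to the right of $A$, up to negligible errors. We then say
that $z$ is \emph{far} from $A$.

We say that $A$ \emph{raises the energy by at most} $\nu$ if
$\sup_e\|(1-\Pi_{e+\nu})A\Pi_e\|\approx0$. Suppose that $W$ is bounded and
self-adjoint, and that $W\Pi_e=\Pi_{e+\nu}W\Pi_e$ for all $e$, with $\nu\ge0$. For
$|s|\le R^{1/8}$ the operator $e^{isW}$ is $\approx$ to its Taylor polynomial of
degree $\lfloor R^{1/6}\rfloor$, so it raises the energy by at most
$R^{1/6}\nu$. By Fourier transformation the same holds for $f(W)$. In particular
$f(Z(z))$ raises the energy by at most $ER^{-7/12}=o(\delta)$.

Let $\cF$ be the set of smooth real functions on $[0,1]$ which vanish near $0$.
These functions do not depend on $n$.

\begin{definition}
A sequence of vectors $\Phi$ is called low if $\Pi_{E-\Delta+\nu}\Phi\approx\Phi$
for some $\nu=o(\Delta)$. We denote by $\cC$ the set of low sequences with
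$f(Z)\Phi\approx\Phi$ for some $f\in\cF$. We write $A=O_\cC(R^{-q})$ if
$\langle\Psi,A\Phi\rangle=O(R^{-q})$ for all bounded $\Phi,\Psi\in\cC$, and
$A\sim B$ if $A-B=O_\cC(R^{-q})$ for all $q$.
\end{definition}

\begin{lem}\label{class}
Let $z,z'=O(r)$.
\begin{enumerate}
\item[(a)] If $f,f_1\in\cF$, $f_1=1$ near $\mathrm{supp}\,f$ and $\Phi$ is low,
then
$$f_1(Z(z'))f(Z(z))\Phi\approx f(Z(z))\Phi\;.$$
\item[(b)] $\cC$ is a linear space. It contains $f(Z(z))\Phi$ for $f\in\cF$ and
low $\Phi$, and it is invariant under $V(z)$.
\item[(c)] If $A$ is half-local, $\Phi\in\cC$ and $A\Phi$ is low, then
$A\Phi\in\cC$. If in addition $\Phi$ is bounded and $A=O_\cC(R^{-q})$, then
$\|A\Phi\|=O(R^{-q})$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) By (M1) the operator $Z(z)-Z(z')$ has norm $O(R^{-5})$ on $\Ran\Pi_E$, and it
maps low vectors to low vectors. Hence, for each $m$,
$\|(Z(z)-Z(z'))^m\Phi\|$ is $O(R^{-5m})\|\Phi\|$ up to a negligible term.

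Suppose first that $Z(z)\approx Z_1$ and $Z(z')\approx Z_2$, where $Z_1,Z_2$ are
positive contractions with disjoint supports. On $[0,1]^2$ we have
$|(1-f_1(u_2))f(u_1)|\le C_m|u_1-u_2|^m$. Since $Z_1$ and $Z_2$ commute,
$$\|(1-f_1(Z_2))f(Z_1)\Phi\|\le C_m\|(Z_1-Z_2)^m\Phi\|$$
for every $m$, which proves the claim in this case.

In general choose $z''$ far from $Z(z)$ and $Z(z')$, and $f_2\in\cF$ with $f_2=1$
near $\mathrm{supp}\,f$ and $f_1=1$ near $\mathrm{supp}\,f_2$. Then apply the
special case to the pairs $(z,z'')$ and $(z'',z')$.

(b) This follows from (a) and $V(z)f(Z)=f(Z(z))V(z)$.

(c) Take $z$ far from $A$. By (a) there is $f_1\in\cF$ with
$\Phi\approx f_1(Z(z))\Phi$. Thus $A\Phi\approx f_1(Z(z))A\Phi$, which lies in
$\cC$ by (b). For the norm estimate, test $A\Phi$ against the bounded sequence
$A\Phi/(\|A\Phi\|+R^{-q})\in\cC$.
\end{proof}

We split operators into frequency bands of width $\delta$. Fix an even real
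function $\psi\in C^\infty(\RR)$ with support in $[-1,1]$ and
$\sum_{j\in\ZZ}\psi(\cdot+j)=1$. For self-adjoint $A$ and $j\ge1$ put
$A^{(j)}=A_g$ with $\hat g(\nu)=\psi(\nu/\delta+j)$. Define $A^{(0)}$ in the same
way, with an extra factor $1/2$. With $J=\lceil R^{1/2}\rceil$ we have
\begin{gather}\label{bands}
\Pi_EA\Pi_E=\sum_{j=0}^J\Pi_E\big(A^{(j)}+A^{(j)*}\big)\Pi_E\;.
\end{gather}
By (\ref{transfer}), $A^{(j)}$ raises the energy by at most $(1-j)\delta$, and
$A^{(j)*}$ by at most $(1+j)\delta$.

The next lemma turns smallness on $\cC$ into smallness in norm.

\begin{lem}\label{clip}
Let $x=O(r)$ and $s=rR^{-1/4}$. Let $A\in\A((-\infty,x])$ be self-adjoint with
$A=O_\cC(R^{-q})$. Then there is a self-adjoint $A'\in\A((-\infty,x+s])$ with
$A'\sim A$ and $\|A'\|=O(R^{3/4-q})$.
\end{lem}
\begin{proof}
Let $B=A^{(j)}$ with $0\le j\le J$. The space $\cC$ is invariant under time
translations $|t|\le r$, and the remaining times contribute a negligible amount
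to $B$. Hence $B$ and $B^*$ are $O_\cC(R^{-q})$.

Let $\Phi\in\cC$ be bounded. The operators $B$ and $B^*B$ raise the energy by at
most $2\delta=o(\Delta)$. So each of the vectors
$B\Phi,\,B^*B\Phi,\,BB^*B\Phi,\dots$ is low, and repeated use of
Lemma \ref{class}(c) gives
$$\|(B^*B)^m\Phi\|=O(R^{-2mq})\qquad\textrm{for every }m\;.$$

Since $\delta s=R^{1/4}$, we have $B\approx\tilde B:=\EE_{(-\infty,x+s]}B$. Put
$\lambda=R^{1/4-q}$ and
$$B_j'=\tilde B\,\min(1,\lambda/|\tilde B|)\in\A((-\infty,x+s])\;.$$
Then $\|B'_j\|\le\lambda$, and for every $m\ge1$
$$\|(\tilde B-B_j')\Phi\|=\|(|\tilde B|-\lambda)_+\Phi\|
\le\lambda^{1-2m}\||\tilde B|^{2m}\Phi\|=O(\lambda R^{-m/2})\;.$$
Thus $A^{(j)}\Phi\approx B'_j\Phi$, uniformly in $j$. By (\ref{bands}) the
operator $A'=\sum_{j=0}^J(B_j'+B_j'^*)$ has the required properties.
\end{proof}

We can now improve both the distance and the accuracy in (M2).

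\begin{lem}\label{move}
Let $A\in\A((-\infty,0])$ be bounded and self-adjoint, and let $q\in\mathbb{N}$.
Then there is a self-adjoint $Y\in\A((-\infty,-2r])$ with $\|Y\|=O(R^{3/4})$ and
$A-Y=O_\cC(R^{-q})$.
\end{lem}
\begin{proof}
If $\Phi\in\cC$ and $f(Z)\Phi\approx\Phi$, then
$\Phi\approx Z\Pi_E\tilde f(Z)\Phi$ with $\tilde f(u)=f(u)/u$. So (M2) controls
matrix elements between vectors in $\cC$. By Lemma \ref{class}(b) the same is true
of its translates by $r,0,-r,-2r$. We apply these four in turn to a self-adjoint
$B\in\A((-\infty,r])$ of norm $O(R^{-k})$. The result is a self-adjoint
$B^\sharp\in\A((-\infty,-3r])$ with
$$\|B^\sharp\|\le R^4\|B\|,\qquad B-B^\sharp=O_\cC(R^{-k-2})\;.$$

Let $s=rR^{-1/4}$. We claim that for each $k$ there are self-adjoint
$Y_k\in\A((-\infty,-3r])$ and $B_k\in\A((-\infty,ks])$ with
$$A\sim Y_k+B_k,\qquad\|B_k\|=O(R^{-k})\;.$$
For $k=0$ take $Y_0=0$ and $B_0=A$. Given $Y_k$ and $B_k$, note that $ks\le r$
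for large $n$. Put $Y_{k+1}=Y_k+B_k^\sharp$, and obtain $B_{k+1}$ by applying
Lemma \ref{clip} to $B_k-B_k^\sharp$. Then $\|B_{k+1}\|=O(R^{-k-5/4})$, which
proves the claim.

It follows that $A-Y_q=O_\cC(R^{-q})$, and in particular $Y_q=O_\cC(1)$. Applying
Lemma \ref{clip} to $Y_q$ we get $Y$.
\end{proof}

\begin{lem}\label{comm}
Let $A,B$ be local and $\Phi,\Psi\in\cC$. If $B\Phi$ and $B^*\Psi$ are low, then
$\langle\Psi,[A,B]\Phi\rangle\approx0$.
\end{lem}
\begin{proof}
We may assume that $A,B\in\A([-\ell r,\ell r])$ with an integer $\ell$, that $A$
is self-adjoint, and that $A,B,\Phi,\Psi$ are bounded. Fix $q$. We apply
Lemma \ref{move} $\ell+1$ times, translating and rescaling by a power of $R$ each
time. This gives $Y\in\A((-\infty,-(\ell+2)r])$ with $A-Y=O_\cC(R^{-q})$. Now $Y$
commutes with $B$, and $B\Phi,B^*\Psi\in\cC$ by Lemma \ref{class}(c). Therefore
$$\langle\Psi,[A,B]\Phi\rangle=\langle\Psi,(A-Y)B\Phi\rangle
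-\langle B^*\Psi,(A-Y)\Phi\rangle=O(R^{-q})\;.\qedhere$$
\end{proof}

Local observables thus behave on $\cC$ like central ones. Under the spectrum
condition central observables are translation invariant, by the theorems of
Araki and Borchers (\cite{Araki,Borchers}). The next two lemmas give an
approximate version of this. The idea of bounding an energy decreasing operator
by its commutator with its adjoint goes back to Buchholz (\cite{Buchholz}).

\begin{lem}\label{slow}
If $A$ is local and self-adjoint, then
$$A\sim W:=A^{(0)}+A^{(0)*}+A^{(1)}+A^{(1)*}\;.$$
\end{lem}
\begin{proof}
Let $\Phi\in\cC$ and $B=A^{(j)}$ with $2\le j\le J$. By (\ref{bands}) it suffices
to show that $B\Phi\approx0$. Choose $e_0=E-\Delta+o(\Delta)$ with
$\Pi_{e_0}\Phi\approx\Phi$. By Lemma \ref{class}(a) there is $w=f(Z(z))$, with
$f\in\cF$ and $z$ far from $B$, such that $w\Phi\approx\Phi$. Put
$$b(e)=\|Bw\Pi_e\|,\qquad e'=e-(j-\tfrac32)\delta\le e-\delta/2\;.$$

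Let $0\le e\le e_0$. Since $w$ raises the energy by at most $o(\delta)$, we have
$Bw\Pi_e\approx\Pi_{e'}Bw\Pi_e$. Moreover $wB^*\approx B^*w$. Hence
$b(e)\le\|B^*w\Pi_{e'}\|$ up to a negligible term.

If $\Psi\in\Ran\Pi_{e'}$ is bounded, then $w\Psi\in\cC$. The vectors $Bw\Psi$
and $B^*w\Psi$ are low, because $e'+(j+1)\delta+o(\delta)\le e_0+3\delta$. By
Lemma \ref{comm} we get $\|B^*w\Psi\|^2\approx\|Bw\Psi\|^2$. We conclude that
$b(e)\le b(e')$ up to a negligible term, uniformly in $e$.

Starting from $e_0$, we reach a negative energy after $O(R^{1/2})$ such steps,
and there $b$ vanishes. So $b(e_0)\approx0$ and
$B\Phi\approx Bw\Pi_{e_0}\Phi\approx0$.
\end{proof}

\begin{lem}\label{rigid}
If $A$ is local and $z=O(r)$, then $A(z)\sim A$.
\end{lem}
\begin{proof}
Since $c/(4E)\ge1$, the translation $z$ is a sum of $O(R)$ translations of length
at most $c/(4E)$, with partial sums $O(r)$. By Lemma \ref{class}(b) we may thus
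assume $|z|\le c/(4E)$. The spectrum condition then gives
\begin{gather}\label{small}
\|(V(\pm z)-1)\Pi_E\|\le E|t|+E|x|/c\le1/4\;.
\end{gather}

We show by induction on $k$ that $A(z)-A=O_\cC(R^{-k/8})$ for all bounded local
$A$. For $k=0$ this is trivial. Assume it for $k$. We may take $A$ self-adjoint,
and we replace it by the operator $W$ of Lemma \ref{slow}. This operator is
bounded, local and self-adjoint, and $W\Pi_e=\Pi_{e+2\delta}W\Pi_e$ for all $e$.
For $0\le s\le\sigma:=R^{1/8}$ put
$$D=W(z)-W,\qquad U_s=e^{isW},\qquad u_s=U_s(z)U_s^*\;.$$
These operators and their adjoints are local, and they raise the energy by at
most $O(R^{1/6}\delta)=o(\Delta)$. Hence they preserve $\cC$.

Let $\Phi\in\cC$ be bounded. Lemma \ref{comm} with $\Psi=[D,U_s^*]\Phi$ shows
that $[D,U_s^*]\Phi\approx0$. Since $\frac{d}{ds}u_s=iU_s(z)DU_s^*$, we obtain
\begin{gather}\label{duhamel}
(u_\sigma-1)\Phi\approx i\int_0^\sigma u_sD\Phi\,ds\;.
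\end{gather}
The identity
$$u_s-1=V(z)U_s(V(-z)-1)U_s^*+(V(z)-1)$$
and (\ref{small}) give $\|(u_s-1)D\Phi\|\le\frac12\|D\Phi\|$ up to a negligible
term. So the right side of (\ref{duhamel}) has norm at least
$\frac\sigma2\|D\Phi\|$, again up to a negligible term. The left side equals
$(U_\sigma(z)-U_\sigma)U_\sigma^*\Phi$. Its norm is $O(R^{-k/8})$, by the
induction hypothesis for the unitary $U_\sigma$ and Lemma \ref{class}(c). Hence
$\|D\Phi\|=O(R^{-(k+1)/8})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Put $E'=E-\Delta$, $R'=2E'r$ and $\kappa=E'R'^{-3/4}$. For large $n$ we have
$R\le R'\le2R$. Fix $f\in\cF$ with $0\le f\le1$ and $f=1$ on $[1/3,1]$, and define
$$Z'=M_\kappa\big(\EE_{[-2r,2r]}f(Z)\big)
\approx\int_{|t|\le r}\kappa\,g_0(\kappa t)\,f(Z(t,0))\,dt\;.$$
This operator is local and raises the energy by at most $\kappa=o(\Delta)$.
Vectors in $\Ran\Pi_{E'}$ are low. By Lemma \ref{class}(a), $Z'(z)$ maps them into
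$\cC$ for every $z=O(r)$.

Let $|z|\le2r$, $D=Z'(z)-Z'$, and let $\Phi\in\Ran\Pi_{E'}$ be a unit vector. Then
$D\Phi\in\cC$. Lemmas \ref{rigid} and \ref{class}(c) give
$\|D\Phi\|^2\le\|D^2\Phi\|\approx0$. This proves (M1) for large $n$.

Given any sequence of self-adjoint $A\in\A((-\infty,0])$ of norm $1$,
Lemma \ref{move} provides $Y\in\A((-\infty,-2r])$ with $\|Y\|=O(R^{3/4})$ and
$$\|\Pi_{E'}Z'(A-Y)Z'\Pi_{E'}\|=O(R^{-6})\;.$$
So (M2) cannot fail for infinitely many $n$.

It remains to estimate the weight. Since $f=1$ near $\mathrm{supp}\,h$,
Lemma \ref{class}(a) gives $(1-Z')h(Z)\Omega\approx0$. As
$|1-h(u)|\le\|h'\|_\infty|1-u|$, the positive contractions $A=h(Z)$ and
$B=1-h(Z')$ satisfy $BA\Omega\approx0$. Therefore
$$\omega(A+B)^2\le\|(A+B)\Omega\|^2\approx\omega(A^2)+\omega(B^2)\le\omega(A+B)\;.$$
Hence $\omega(A+B)\le1+1/R$ for large $n$, which is the asserted inequality.
\end{proof}

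\begin{proof}[Proof of Theorem \ref{main}]
Choose an integer $R_0\ge\max(R_*,2v^2+2)$ such that
$\sum_{n\ge0}((3/2)^nR_0)^{-1/4}\le1/4$. Let $\eta$ and $a_0$ be given by
Proposition \ref{start} for $R=R_0$. If (\ref{plateau}) holds with $a\ge a_0$,
there is a marker $Z_0$ for $(E_0,r_0)=(1/a,R_0a)$ of weight at least $1/2$.
Proposition \ref{step} then gives markers $Z_n$ for $(E_n,r_n)$, where
$$r_{n+1}=2r_n,\qquad E_{n+1}=E_n(1-R_n^{-1/4}),\qquad R_{n+1}\ge\tfrac32R_n\;.$$
By the choice of $R_0$ we have $E_n\ge1/(2a)$ and $\omega(h(Z_n))\ge1/4$ for all
$n$.

The lemmas of this section apply to the sequence $(Z_n)$ itself. Fix $t\in\RR$,
an observable $A$ with finite support, and $\Phi\in\Ran\Pi_{1/(2a)}$. Since
$E_n-\Delta_n=E_{n+1}\ge1/(2a)$, the constant sequences $\Phi$ and $\Omega$ are
low. With $w_n=h(Z_n(0,3r_n))$, Lemmas \ref{class}(b) and \ref{rigid} give
$$\langle w_n\Phi,(\tau_t(A)-A)w_n\Omega\rangle\to0\;.$$
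Up to a negligible error $w_n$ is supported in $[r_n,5r_n]$, so it commutes
asymptotically with every element of $\A$. A subsequence of $w_n^2$ therefore
converges weakly to a scalar. This scalar is at least $1/16$, because
$\omega(w_n)\ge1/4$. It follows that
$$\langle\Phi,(e^{itH}-1)A\Omega\rangle=0\;.$$
The vectors $A\Omega$ are dense and $t$ is arbitrary, so $H\Phi=0$. The spectrum
condition gives $P\Phi=0$, and thus $\Phi\in\mathbb{C}\Omega$. This proves
$\gamma\ge1/(2a)$.
\end{proof}

\section{Conclusions and Outlook}

Under the spectrum condition each doubling of the length between a microscopic
scale and the inverse gap adds a fixed amount of entanglement. In a conformal
theory $S(2a)-S(a)$ equals $\frac13\log2$ times the central charge, so
Theorem \ref{main} may be read as a lattice version of the statement that the
central charge of a nontrivial unitary theory cannot be arbitrarily small. We
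have not computed the threshold $\eta$, and we do not know whether it can be
chosen independently of $v$ and $c$.

Corollary \ref{log} also restricts the Hamiltonians which can have a given ground
state. A pure translation invariant state with sublogarithmic entropy, for
instance a matrix product state, is either gapped or totally gapless for every
short range interaction of which it is a ground state. This complements the
bounds on the dynamical exponent in \cite{MSW}, where the interaction has to be
frustration free.

We have not determined the type of the half-chain algebra, and our theorem says
nothing about totally gapless states, so these parts of the conjecture in
\cite{LY} are not settled here. The totally gapless states include Luttinger
liquids at irrational filling, whose soft momenta are dense. An extension to
this case would require a substitute for the spectrum condition in
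Lemmas \ref{rs} and \ref{rigid}.

\end{document}
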